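\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\arcsinh}{arcsinh}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\arctanh}{arctanh}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Maximal Gap between End of the World Branes\\ from Open-Closed Duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Classical AdS$_3$ gravity gives the weight $h^{(min)}_{ab}=c/24$ to the lightest open string between two different end of the world branes, and this value has been conjectured to be maximal. We find the optimal large $c$ bound that follows from open-closed duality and unitarity. For two branes of pure gravity with $g$-functions $g_a,g_b$ it is
\[
h^{(min)}_{ab}\le \frac{c}{24}\Big[1+\frac{4}{\pi^2}\arcsinh^2\big((g_ag_b)^{-3/c}\big)\Big]+O(\sqrt{c\log c}).
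\]
We extend it to any number of branes, and prove optimality by constructing positive solutions of the annulus equations with continuous spectra. The bound tends to $c/24$ for branes near critical tension and for very large families of branes. The same method gives the optimal large $c$ bounds on the boundary entropy. It also shows that every compact unitary CFT has a nontrivial primary with $\Delta\le \frac{c}{12}[1+\frac{4}{\pi^2}\log^2(1+\sqrt2)]+o(c)\simeq c/9.1266$. This improves the analytic bound $c/8.503$ and is the exact asymptotics of the spinless modular bootstrap.
\end{abstract}

\section{Introduction}

In the AdS/BCFT correspondence \cite{KR,Ta,FTT}, a conformal boundary condition is represented by an end of the world brane. Miyaji, Takayanagi and Ugajin \cite{MTU} used this to compute overlaps of boundary states in pure AdS$_3$ gravity. They found that the lightest open string between two different boundaries has
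\begin{equation}\label{mtu}
h^{(min)}_{ab}=\frac{c}{24},
\end{equation}
and proposed that no two dimensional BCFT has a larger gap. Their result comes from a classical saddle point. Here we ask which upper bound can be proved in the CFT.

Later work showed that matter at a junction of branes can produce any smaller value \cite{MM,BKSS}. The annulus bootstrap \cite{FKS,CMW} bounds the entropy of a single boundary. In particular, Collier, Maz\'a\v{c} and Wang \cite{CMW} gave analytic bounds when the boundary gap is at least $(c+8)/16$ or the bulk scalar gap is at least $(c+8)/8$. Four point functions give further constraints once the weight of one boundary changing operator is known. They were applied to direct sums of boundaries in \cite{FHKT}. These results do not determine the largest allowed value of $h^{(min)}_{ab}/c$.

The closely related problem on the torus goes back to Hellerman \cite{He}. The best unconditional bound on the lightest primary at large $c$ is $\Delta_1\lesssim c/8.503$ \cite{HMR}, and numerical extrapolation gives about $c/9.1$ \cite{AHT}. See \cite{Pe} for the current status and for a stronger bound that assumes spectral rigidity. In the other direction, Chang, Liu and Ma \cite{CLM} constructed modular invariant spectra with integer degeneracies whose gap exceeds $(c-1)/12$ by a small fixed fraction.

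We solve the large $c$ annulus problem, and with it the spinless torus problem. The answer is expressed through one function,
\begin{equation}\label{H}
H(\gamma)=\frac{c-1}{24}\Big[1+\frac{4}{\pi^2}\arcsinh^2\big(\gamma^{-3/(c-1)}\big)\Big].
\end{equation}
Up to $o(c)$, two branes of pure gravity obey $h^{(min)}_{ab}\le H(g_ag_b)$, and among $N$ branes with equal $g$ some pair obeys $h^{(min)}_{ab}\le H((N-1)g^2)$ (Theorem \ref{main}). The annulus equations and positivity give nothing better (Theorem \ref{sharp}). Thus (\ref{mtu}) is the limit of the optimal bound as $c^{-1}\log\gamma\to\infty$. A companion inequality holds in every compact unitary CFT (Theorem \ref{univ}) and gives our results on the boundary entropy and the torus.

Our test function has the sign pattern introduced by Cohn and Elkies \cite{CE}, whose relation to the modular bootstrap was found in \cite{HMR}. The asymptotics of the Cohn--Elkies problem, which concerns $U(1)^c$ characters, were recently determined in \cite{OAI}, also with the help of potential theory in a strip. Approximating a Green potential by a Blaschke product is a classical technique \cite{Ga,ST}. What is new here is the explicit potential for Virasoro characters, and its use to build both the test function and the matching solutions.

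In section two we write open-closed duality as a Fourier sum rule. Section three constructs the test function. Section four derives the bound for pure gravity and proves that it is optimal. Section five treats general CFTs, and section six discusses what remains open. A convergence argument is left to appendix A.

\section{BCFT and Open-Closed Duality}

We consider a compact unitary CFT with $c>25$ and a unique vacuum, together with distinct elementary boundary conditions $a=1,\dots,N$.

\subsection{Boundary States}

Each boundary state is a combination of Ishibashi states \cite{Is,Ca},
\begin{equation}
|B_a\rangle=g_a|I_0\rangle+\sum_k B^a_k|I_k\rangle,\qquad g_a>0,
\end{equation}
where $k$ runs over the non-vacuum scalar primaries. With $H_c=L_0+\bar L_0-c/12$ and $\beta=2\pi/t$, open-closed duality is
\begin{equation}\label{oc}
Z_{ab}(t)=\mathrm{Tr}_{ab}\,e^{-2\pi t(L_0-c/24)}=\langle B_a|e^{-\frac{\beta}{2}H_c}|B_b\rangle .
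\end{equation}
We set
\begin{equation}
\xi=\frac{c-1}{24},\qquad \lambda=4\pi\xi,\qquad \kappa=\sqrt{1-1/\xi}.
\end{equation}
The weights of the non-identity open string primaries are written as $h_j=\xi(1+x_j^2)$, and the dimensions of the bulk scalars as $\Delta_k=2\xi(1+p_k^2)$. Above the threshold $h=\xi$, the momenta $x_j,p_k$ are real and non-negative. The finitely many primaries below it have momenta in $i(0,1)$.

The non-vacuum characters are $f_t(x)/\eta(it)$ with $f_t(x)=e^{-\lambda tx^2/2}$. The vacuum character is $\chi_0(t)=V(f_t)/\eta(it)$, where
\begin{equation}
V(f)=f(i)-f(i\kappa).
\end{equation}

\subsection{Sum Rules}

Define $\hat f(p)=\sqrt{\lambda/2\pi}\int f(x)e^{i\lambda px}dx$. Integrals without limits are over $\mathbb R$. Since $\hat f_t=t^{-1/2}f_{1/t}$ and $\eta(i/t)=t^{1/2}\eta(it)$, equation (\ref{oc}) says that
\begin{equation}\label{sum}
\delta_{ab}V(f)+\sum_{j\in ab}f(x_j)=g_ag_bV(\hat f)+\sum_k\overline{B^a_k}B^b_k\,\hat f(p_k)
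\end{equation}
for all $f=f_t$. Call $f$ \emph{admissible} if it is even and entire and has Gaussian decay in every horizontal strip. Appendix A shows that (\ref{sum}) holds for all admissible $f$.

In the dual channel the vacuum becomes the Cardy density:
\begin{equation}\label{rho}
V(\hat f)=\int\rho f,\qquad V(f)=\int\rho\hat f,\qquad
\rho(x)=\sqrt{\frac{\lambda}{2\pi}}\,(\cosh\lambda x-\cosh\lambda\kappa x).
\end{equation}
The last bracket equals $\frac12e^{\lambda|x|}(1-e^{-\lambda(1+\kappa)|x|})(1-e^{-\lambda(1-\kappa)|x|})$, and $\lambda(1\pm\kappa)\ge2\pi$. Hence
\begin{equation}\label{rhob}
(1-e^{-2\pi|x|})^2\le \sqrt{8\pi/\lambda}\;e^{-\lambda|x|}\rho(x)\le1 .
\end{equation}

\subsection{Examples: Free Scalar and Monster CFT}

No bound on $h^{(min)}_{ab}$ can depend on $c$ alone. For two Dirichlet conditions of a free scalar on a large circle, the gap grows as the square of their separation.

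A large bulk gap does not by itself enforce (\ref{mtu}) either. The Monster CFT has $c=24$ and bulk gap $c/12$. It has boundary states with $g=1$ whose overlaps are McKay--Thompson series \cite{CGH}. For the class 4D the series is $\eta(2\tau)^{12}/\eta(4\tau)^{12}$ \cite{CN}. In the open channel this becomes
\[
64\,\eta(\tau/2)^{12}/\eta(\tau/4)^{12}=64\,q^{1/8}+\cdots ,
\]
so $h^{(min)}_{ab}=\frac98\cdot\frac{c}{24}$. Tensor powers keep this ratio at arbitrarily large $c$, although they have many light states.

\section{An Optimal Test Function}

For $r>0$ define
\begin{equation}
s(r)=-\frac{2}{\pi}\log\sinh\frac{\pi r}{2},\qquad
\sinh\frac{\pi r}{2}\,\sinh\frac{\pi r^\vee}{2}=1 .
\end{equation}
Then $s(r^\vee)=-s(r)$ and $s'(r)\le-1$. The function (\ref{H}) satisfies $H(e^{\lambda s(r)})=\xi(1+r^2)$. All our upper bounds follow from the next lemma.

\begin{lemma}\label{test}
Let $r$ lie in a fixed compact subset of $(0,\infty)$, and put $E=C\sqrt{\lambda\log\lambda}$ with a sufficiently large constant $C$. For all large $\lambda$ there is an admissible $f$, real on $\mathbb R$, such that
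\begin{enumerate}
\item[(i)] $f(x)\le0$ for real $|x|\ge r$;
\item[(ii)] $\hat f\ge0$ on $\mathbb R$ and on $i[-1,1]$, and $V(\hat f)=1$;
\item[(iii)] $|f(z)|\le e^{E+\lambda s(r)}$ for $|\Im z|\le1$, and $|f(x)|\le e^{E-\lambda|x|}$ for real $x$;
\item[(iv)] $\hat f(p)\le e^{E+\lambda s(r)-(\lambda+1)|p|}$ for real $p$.
\end{enumerate}
\end{lemma}

The function must decay faster than the Cardy density grows, while staying small near the vacuum point $z=i$. We achieve this by placing many zeros on the real axis, with a density read off from an electrostatic problem. From now on $C$ denotes constants independent of $\lambda$.

\subsection{A Potential on a Slit Strip}

For $\ell>0$, let $\Omega_\ell$ be the strip $|\Im z|<1$ with the real half lines $|x|\ge\ell$ removed. On this simply connected domain define
\begin{equation}\label{U}
U'(z)=\frac{2}{\pi}\arcsin\frac{\sinh(\pi z/2)}{\sinh(\pi\ell/2)},\qquad W=\Re U .
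\end{equation}
The principal branch is holomorphic there, because in the strip $\sinh(\pi z/2)$ is real only for real $z$. We choose $U(0)$ real and such that $W(i)=0$. Then $W(z)=W(-z)=W(\bar z)$, and $W$ is continuous on the closed strip. We need four properties.

First, $U'$ is imaginary on $\Im z=\pm1$. Therefore
\begin{equation}\label{W1}
W=0\quad\text{on }\Im z=\pm1 .
\end{equation}

Second, integrating along the imaginary axis gives, for $0\le y<1$,
\begin{equation}\label{W2}
0<W(iy)=\frac2\pi\int_y^1\arcsinh\frac{\sin(\pi u/2)}{\sinh(\pi\ell/2)}\,du\le(1-y)\,\ell^\vee .
\end{equation}

Third, on the real axis $0<\partial_xW<1$ for $0<x<\ell$, and $\partial_xW=1$ for $x>\ell$. As $x\to+\infty$ in the upper half of the strip, $U'(z)=1+i(z+s(\ell))+o(1)$. So $\partial_yW=-x-s(\ell)+o(1)$, and (\ref{W1}) gives $W(x)=x+s(\ell)+o(1)$. It follows that
\begin{equation}\label{W3}
W(x)=|x|+s(\ell)\ \ (|x|\ge\ell),\qquad W(x)>|x|+s(\ell)\ \ (|x|<\ell).
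\end{equation}
Also $W(x)\ge W(0)$ for all real $x$.

Fourth, the jump of $\partial_yW$ across the slits gives $-\nabla^2W=2\pi n(x)\delta(y)$, where
\begin{equation}
n(x)=\frac{2}{\pi^2}\arccosh\frac{\sinh(\pi|x|/2)}{\sinh(\pi\ell/2)}\quad(|x|\ge\ell)
\end{equation}
and $n=0$ otherwise. Note that $n(x)\sim|x|/\pi$ at infinity. The Dirichlet Green function of the strip with its pole at the origin is
\[
G(x+iy)=-\log\Big|\tanh\frac{\pi (x+iy)}{4}\Big|
=\frac12\log\frac{\cosh(\pi x/2)+\cos(\pi y/2)}{\cosh(\pi x/2)-\cos(\pi y/2)} .
\]
It is non-negative and decreases with $|x|$. We have
\begin{equation}\label{W4}
W(z)=\int G(z-u)\,n(u)\,du .
\end{equation}
Indeed, the difference of the two sides is harmonic in the strip, vanishes on its boundary and grows at most linearly. It is therefore zero by the Phragm\'en--Lindel\"of principle.

\subsection{A Blaschke Product}

For $m\ge1$ define $u_j>0$ by $m\int_0^{u_j}n=j-\frac12$, and set
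\begin{equation}
\Theta(z)=\prod_{j\ge1}\tanh\frac{\pi(u_j-z)}{4}\,\tanh\frac{\pi(u_j+z)}{4}.
\end{equation}
Since $u_j$ grows like $\sqrt j$, the product is holomorphic for $|\Im z|<2$. It is even and real on $\mathbb R$, and $|\Theta|\le1$ for $|\Im z|\le1$. We claim that, uniformly for $\ell$ in compact subsets of $(0,\infty)$,
\begin{align}
|\Theta(x)|&\le Cm^3(1+|x|)^3e^{-mW(x)}&&(x\in\mathbb R),\label{B1}\\
\Theta(iy)&\ge C^{-1}e^{-mW(iy)}&&(\tfrac12\le y\le1).\label{B2}
\end{align}

The zeros $\pm u_j$ cut the real line into intervals, each of unit mass for the measure $mn(u)du$. Moreover $-\log|\Theta(z)|$ is the sum of $G(z-u)$ over the zeros $u$. We compare this sum with $m$ times (\ref{W4}).

For (\ref{B1}) we may assume that $x$ is not a zero. An interval not containing $x$ contributes to $mW(x)$ at most the value of $G(x-u)$ at its endpoint nearest to $x$. This uses each zero once. For the interval containing $x$, choose $D=Cm(1+|x|)\ge1$ that bounds $mn$ on $[x-1,x+1]$. Its contribution is at most
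\[
G(1/D)+D\int_{-1/D}^{1/D}G(u)\,du\le3\log D+C .
\]
This proves (\ref{B1}).

For (\ref{B2}), the paired factors of $\Theta(iy)$ are complex conjugates, so $\Theta(iy)>0$. For $j\ge2$, the term $G(iy-u_j)$ is at most the contribution of $[u_{j-1},u_j]$ to $mW(iy)$. The same holds for $-u_j$. The two terms with $j=1$ are each at most $G(i/2)$.

\subsection{Proof of Lemma \ref{test}}

Let $A\ge1$ be a constant to be fixed below, and choose
\[
\epsilon=A\sqrt{\frac{\log\lambda}{\lambda}},\qquad Y=1+\epsilon,\qquad
\ell^\vee=\frac{r}{Y^3},\qquad m=\frac{\lambda Y^2}{4}.
\]
We take $\lambda$ large enough that $\epsilon\le1$. Define
\begin{equation}
\begin{gathered}
\varphi(p)=\Theta(p/Y)^2e^{-p^2},\qquad
\psi(z)=\int\varphi(p)\,e^{i\lambda pz/2}dp,\\
f_0(z)=(r^2-z^2)\,e^{-z^2/r^2}\,\psi(z)^2 .
\end{gathered}
\end{equation}
The function $\psi$ is even, entire, real on $\mathbb R$ and bounded on horizontal strips. Thus $f_0$ is admissible.

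\paragraph{Signs.}
On the real axis $f_0\ge0$ for $|x|\le r$ and $f_0\le0$ for $|x|\ge r$. Also
\[
\int(r^2-x^2)e^{-x^2/r^2}e^{iqx}dx=\sqrt\pi\,r^3\Big(\frac12+\frac{q^2r^2}{4}\Big)e^{-q^2r^2/4}>0 .
\]
Since $\varphi\ge0$, the transform $\hat f_0$ is a convolution of three non-negative functions. So $\hat f_0\ge0$ on $\mathbb R$.

\paragraph{Upper bounds.}
In this subsection $X\preceq X'$ means $X\le C\lambda^CX'$, with $C$ independent of $A$. We have
\begin{align}
|\psi(x)|&\preceq e^{-\lambda Y|x|/2}&&(x\in\mathbb R),\label{P1}\\
|\psi(x)|&\preceq e^{-\lambda W(0)/2}&&(x\in\mathbb R),\label{P2}\\
|\psi(z)|^2&\preceq e^{\lambda Y^2s(r/Y^3)}&&(|\Im z|\le Y).\label{P3}
\end{align}
For (\ref{P1}), move the contour to $\Im p=\pm Y$ and use $|\Theta|\le1$. The other two follow from (\ref{B1}). For (\ref{P2}) we use $W\ge W(0)$. For (\ref{P3}) we use (\ref{W3}) in the form
\[
2mW(p/Y)\ge\tfrac12\lambda Y|p|-\tfrac12\lambda Y^2s(r/Y^3).
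\]

\paragraph{The vacuum term.}
By (\ref{P1}), Fourier inversion for $\varphi$ is valid for $|\Im p|<Y$. At $p=i$, equations (\ref{B2}) and (\ref{W2}) give
\begin{equation}\label{inv}
\frac{\lambda}{4\pi}\int\psi(x)\cosh\frac{\lambda x}{2}\,dx=\varphi(i)
\succeq e^{-2m(1-1/Y)\ell^\vee}=e^{-\lambda\epsilon r/(2Y^2)} .
\end{equation}
By (\ref{P1}), the region $|x|>r/Y$ contributes $\preceq e^{-\lambda\epsilon r/(2Y)}$ in absolute value. Relative to the right side of (\ref{inv}), this is smaller by the factor
\[
e^{-\lambda\epsilon^2r/(2Y^2)}\le\lambda^{-A^2r/8}.
\]
We fix $A$ so large that this factor beats all the powers of $\lambda$ hidden in $\preceq$. By (\ref{P2}), the region $|x|<x_0:=W(0)/2$ contributes $\preceq e^{-\lambda W(0)/4}$. This is also negligible, since $W(0)$ is bounded below and $\epsilon\to0$.

The lower bound (\ref{inv}) therefore holds for the integral over $x_0\le|x|\le r/Y$ alone. On this set $\cosh^2(\lambda x/2)\le C\rho(x)$ by (\ref{rhob}), and $r^2-x^2\ge r^2\epsilon/2$. The Cauchy--Schwarz inequality gives
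\[
\int_{|x|\le r}\rho f_0\succeq e^{-\lambda\epsilon r/Y^2}.
\]
On the other hand, (\ref{P1}) gives $\int_{|x|\ge r}\rho|f_0|\preceq e^{-\lambda\epsilon r}$, which is negligible by the choice of $A$. Thus
\begin{equation}\label{vac}
V(\hat f_0)=\int\rho f_0\succeq e^{-\lambda\epsilon r}.
\end{equation}

\paragraph{Conclusion.}
Put $f=f_0/V(\hat f_0)$. Property (i) is clear. Since $\lambda Y^2s(r/Y^3)=\lambda s(r)+O(\lambda\epsilon)$, property (iii) follows from (\ref{P1}), (\ref{P3}) and (\ref{vac}). For (iv), move the contour in $\hat f$ to $\Im z=\pm Y$, apply (\ref{P3}) and (\ref{vac}), and note that $\lambda Y\ge\lambda+1$.

It remains to check $\hat f(iy)\ge0$ for $0\le y\le1$. The ratio $Q(x)=\cosh(\lambda yx)/\rho(x)$ decreases with $|x|$, because $\cosh(\lambda yx)/\cosh\lambda x$ is non-increasing and $\rho(x)/\cosh\lambda x$ is increasing. Hence $(Q(x)-Q(r))f(x)\ge0$, and
\[
\int f(x)\cosh(\lambda yx)\,dx\ge Q(r)\int\rho f>0 .
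\]
This completes (ii) and the proof. \qed

\section{Holographic Analysis in AdS$_3$/BCFT$_2$}

\subsection{The Annulus in Pure Gravity}

With the AdS radius set to one, a brane of tension $|T_a|<1$ has $\log g_a=\frac c6\arctanh T_a$ \cite{Ta}. For identical boundaries there are two saddles, with connected and disconnected branes \cite{Ta,MTU}. They describe the vacuum of the open and the closed channel respectively. Completing each by its Virasoro descendants gives
\begin{equation}\label{grav}
Z^{grav}_{aa}(t)=\chi_0(t)+g_a^2\,\chi_0(1/t).
\end{equation}
For $a\ne b$ only the disconnected saddle exists. By (\ref{rho}) its open string density is $g_ag_b\rho(x)$, which starts at $h=\xi$. This is (\ref{mtu}).

We make no assumption about $Z_{ab}$ for $a\ne b$. About $Z_{aa}$ we assume only an inequality, with a parameter $K$:
\begin{quote}
{\bf (P)} For each $a$, we have $B^a_k=0$ whenever $\Delta_k<2\xi$, and
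\[
\sum_{0\le p_k\le p}|B^a_k|^2\le Ke^{\lambda p}\qquad\text{for all }p\ge0 .
\]
\end{quote}
In (\ref{grav}) the non-vacuum closed strings have density $\rho(p)$, and $\int_{-p}^p\rho\le e^{\lambda p}$. So (\ref{grav}) obeys (P) with $K=1$. By \emph{branes of pure gravity} we mean boundary conditions obeying (P) with $K=e^{o(c)}$. The explicit error term in the abstract applies when $\log K=O(\sqrt{c\log c})$.

\subsection{The Bound on the Gap}

For $N\ge2$, let $\Gamma$ be the largest eigenvalue of the matrix $g_ag_b(1-\delta_{ab})$. For two branes $\Gamma=g_1g_2$. For $N$ branes with equal $g$, $\Gamma=(N-1)g^2$.

\begin{theorem}\label{main}
Assume {\rm (P)}, and let $c\to\infty$ with $c^{-1}\log(\Gamma/K)$ bounded. Then
\begin{equation}
\min_{a\ne b}h^{(min)}_{ab}\le H(\Gamma/K)+O(\sqrt{c\log c}).
\end{equation}
The implied constant depends only on the bound on $c^{-1}|\log(\Gamma/K)|$.
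\end{theorem}

\begin{proof}
Define $R$ by $e^{\lambda s(R)}=\Gamma/K$ and put $r=R+2E/\lambda$. Suppose that $h^{(min)}_{ab}\ge\xi(1+r^2)$ for all $a\ne b$. Let $v$ be a unit eigenvector for $\Gamma$ with non-negative entries, which exists by the Perron--Frobenius theorem.

Insert the function of Lemma \ref{test} into (\ref{sum}), multiply by $v_av_b$ and sum over $a\ne b$. The open channel is non-positive by (i), so
\[
0\ge\Gamma+\sum_k\Big(\Big|\sum_av_aB^a_k\Big|^2-\sum_av_a^2|B^a_k|^2\Big)\hat f(p_k).
\]
By (ii) we may drop the first term in the bracket. Summation by parts turns (P) into $\sum_k|B_k^a|^2e^{-(\lambda+1)p_k}\le(\lambda+1)K$. Using (iv) and $s'\le-1$ we obtain
\[
\Gamma\le(\lambda+1)Ke^{E+\lambda s(r)}\le(\lambda+1)e^{-E}\,\Gamma .
\]
This is false for large $\lambda$. Finally, $\xi(1+r^2)=H(\Gamma/K)+O(E)$.
\end{proof}

In terms of the tensions, two branes of pure gravity obey
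\begin{equation}\label{tension}
h^{(min)}_{ab}\le\frac{c}{24}\left[1+\frac{4}{\pi^2}
\arcsinh^2\!\left(\sqrt[4]{\frac{(1-T_a)(1-T_b)}{(1+T_a)(1+T_b)}}\,\right)\right]+o(c).
\end{equation}
For tensionless branes the square bracket is $1+r_*^2=1.3148\ldots$, where
\begin{equation}
r_*=r_*^\vee=\frac2\pi\log(1+\sqrt2).
\end{equation}
For $T_a=T_b=T\to1$ it is $1+\frac{2}{\pi^2}(1-T)+\cdots$.

Many branes have the same effect as a large tension. The number of boundary states at inverse temperature $\beta$ was estimated in \cite{MTU} as $N=e^{\pi^2c/3\beta}$. Among that many branes of pure gravity with $T_a\ge0$, Theorem \ref{main} gives a pair with
\begin{equation}
h^{(min)}_{ab}\le\frac{c}{24}\Big(1+\frac{4}{\pi^2}e^{-2\pi^2/\beta}\Big)+o(c).
\end{equation}
In the limit $\beta\to0$ considered there, taken after $c\to\infty$, the gap common to all pairs is therefore at most $c/24$.

\subsection{Optimality}

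By a \emph{positive solution} we mean a solution of (\ref{oc}) for all $a,b,t$ in which the non-vacuum sums in (\ref{sum}) are replaced by integrals. The open string densities must be non-negative, and the closed string density must be a positive semidefinite matrix in $a,b$. Bounds derived from linear functionals and positivity apply to such solutions as well.

\begin{theorem}\label{sharp}
Fix $0<r<R$ and $0<r'<R^\vee$, and let $\gamma=e^{\lambda s(R)}$. For all sufficiently large $c$ the following hold.
\begin{enumerate}
\item[(a)] For any $g_1,\dots,g_N>0$ with $\Gamma\le\gamma$, there is a positive solution in which every $Z_{aa}$ equals (\ref{grav}) exactly and $h^{(min)}_{ab}=\xi(1+r^2)$ for all $a\ne b$.
\item[(b)] There is a positive solution with one boundary and $g^2=\gamma$, whose non-vacuum primaries have $h\ge\xi(1+r^2)$ and $\Delta\ge2\xi(1+r'^2)$.
\end{enumerate}
\end{theorem}

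Since $r$ can be arbitrarily close to $R$, part (a) shows that the leading term of Theorem \ref{main} cannot be lowered. The proof moves spectral weight out of the gaps, using the potential (\ref{U}) again. A different iterative correction of a gravitational spectrum was used for the torus in \cite{CLM}.

\begin{lemma}\label{sweep}
In the setting of Theorem \ref{sharp}, let $\alpha,\alpha'$ be real even densities supported on $|x|\le r$ and $|p|\le r'$, with $|\alpha|\le\gamma|\rho|$ and $|\alpha'|\le|\rho|$. Then there are real even densities $\sigma,\sigma'$ supported on $|x|\ge r$ and $|p|\ge r'$, with $|\sigma|\le\frac12\gamma\rho$ and $|\sigma'|\le\frac12\rho$ there, such that for all $f=f_t$
\begin{equation}
\int\alpha f+\int\alpha'\hat f=\int\sigma f+\int\sigma'\hat f .
\end{equation}
\end{lemma}

\begin{proof}
Write $f(z)=\int F(z,p)\hat f(p)\,dp$ with $F(z,p)=\sqrt{\lambda/2\pi}\cos\lambda pz$. We use only the following facts about $F$ and $\rho$:
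\begin{equation}\label{facts}
\begin{aligned}
&|F(z,p)|\le F(i,p)&&\text{for }|\Im z|\le1,\\
&F(i,p)+|\rho(p)|\le C\sqrt\lambda\,e^{\lambda|p|}&&\text{for }|p|\le\max(r,r'),\\
&F(i,p)+e^{\lambda|p|}\le C\rho(p)&&\text{for }|p|\ge\min(r,r').
\end{aligned}
\end{equation}
Say that a pair supported inside the gaps has size at most $M$ if $|\alpha|\le M\gamma e^{\lambda|x|}$ and $|\alpha'|\le Me^{\lambda|p|}$. The given pair has size at most $C\sqrt\lambda$.

Take $\ell=R$ in (\ref{U}). For real $|x|\le r$, Cauchy's formula gives
\[
f(x)=\frac{1}{2\pi i}\oint_{\partial\Omega_R}f(z)\,e^{\lambda(U(z)-U(x))}\,\frac{e^{-(z-x)^2}}{z-x}\,dz .
\]
The contour consists of the lines $\Im z=\pm1$ and both sides of each slit. Nothing comes from infinity, because $W$ grows only linearly. Integrating against $\alpha$, we get
\begin{equation}\label{cauchy}
\int\alpha f=\oint_{\partial\Omega_R}f\,e^{\lambda U}\Phi\,dz,\qquad
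\Phi(z)=\frac{1}{2\pi i}\int\alpha(x)e^{-\lambda U(x)}\frac{e^{-(z-x)^2}}{z-x}\,dx .
\end{equation}
By (\ref{W3}) there is a $d>0$ such that $W(x)\ge|x|+s(R)+d$ for $|x|\le r$. Hence $|\alpha e^{-\lambda U}|\le Me^{-\lambda d}$. On the contour $|z-x|\ge\min(1,R-r)$, so
\[
|\Phi(z)|\le CMe^{-\lambda d}e^{-(\Re z)^2/2}.
\]

On the slits $|e^{\lambda U}|=\gamma e^{\lambda|x|}$. They contribute to (\ref{cauchy}) an integral of $f$ over $|x|\ge R$, against a density bounded by $CMe^{-\lambda d}\gamma e^{\lambda|x|}$. On the two lines $|e^{\lambda U}|=1$. Writing $f$ there in terms of $\hat f$, we obtain an integral of $\hat f$ over $\mathbb R$, against a density bounded by $CMe^{-\lambda d}F(i,p)$. We may replace both densities by their real even parts.

Treat $\int\alpha'\hat f$ in the same way with $\ell=R^\vee$, using $e^{\lambda s(R^\vee)}=1/\gamma$ and decreasing $d$ if necessary. This gives a closed channel density on $|p|\ge R^\vee$ bounded by $CMe^{-\lambda d}e^{\lambda|p|}$. It also gives an open channel density bounded by $CMe^{-\lambda d}\gamma F(i,x)$.

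By (\ref{facts}), we have replaced a pair of size $M$ by two pieces. One lies outside the gaps and is bounded by $CMe^{-\lambda d}(\gamma\rho,\rho)$. The other lies inside and has size at most $C\sqrt\lambda\,e^{-\lambda d}M$. We repeat the step on the inside piece. For large $\lambda$ the sizes decrease geometrically, so the remainder tends to zero for each $f_t$. The outside pieces sum to densities bounded by $C\sqrt\lambda\,e^{-\lambda d}(\gamma\rho,\rho)$, which is less than $\frac12(\gamma\rho,\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
For (a), apply Lemma \ref{sweep} with $\alpha=\gamma\rho$ on $|x|\le r$ and $\alpha'=0$. With (\ref{rho}) it gives
\[
g_ag_b\int_{|x|\ge r}\Big(\rho+\frac{\sigma}{\gamma}\Big)f
=g_ag_bV(\hat f)-\frac{g_ag_b}{\gamma}\int\sigma'\hat f .
\]
We use this for $a\ne b$ and (\ref{grav}) for $a=b$. The open string density above is at least $\frac12g_ag_b\rho$ on $|x|\ge r$. The closed string density is
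\[
\rho(p)\,\delta_{ab}-\frac{\sigma'(p)}{\gamma}\,g_ag_b(1-\delta_{ab}).
\]
The matrix $g_ag_b(1-\delta_{ab})$ has norm $\Gamma\le\gamma$, and $|\sigma'|\le\rho/2$. So this density is positive semidefinite.

For (b), start from the identity $V(f)+\gamma\int\rho f=\gamma V(\hat f)+\int\rho\hat f$. Apply the lemma with $\alpha=\gamma\rho$ on $|x|\le r$ and $\alpha'=-\rho$ on $|p|\le r'$. The result is
\begin{equation}\label{both}
V(f)+\int_{|x|\ge r}(\gamma\rho+\sigma)f=\gamma V(\hat f)+\int_{|p|\ge r'}(\rho-\sigma')\hat f ,
\end{equation}
and both densities are positive.
\end{proof}

\section{Generalizations beyond Pure Gravity}

We now drop assumption (P). Throughout this section $r$ and $r'$ lie in a fixed compact subset of $(0,\infty)$, and $c$ is large.

\subsection{A Bound for Arbitrary BCFTs}

\begin{theorem}\label{univ}
In any compact unitary CFT, any $N\ge1$ boundary conditions satisfy
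\begin{equation}\label{count}
\Big(\sum_ag_a\Big)^2\le e^{E}\sum_{h_j<\xi(1+r^2)}w_j,\qquad
w_j=\begin{cases}e^{\lambda s(r)},&h_j<\xi,\\[2pt]
\min\big(e^{\lambda s(r)},e^{-\lambda x_j}\big),&h_j\ge\xi .\end{cases}
\end{equation}
The sum runs over the primaries of all $N^2$ open string sectors, including the identities.
\end{theorem}

\begin{proof}
Insert the function of Lemma \ref{test} into (\ref{sum}) and sum over all $a,b$. The closed channel gives $(\sum_ag_a)^2+\sum_k|\sum_aB^a_k|^2\hat f(p_k)$, which is at least $(\sum_a g_a)^2$ by (ii). In the open channel, drop the terms with $x_j\ge r$ by (i) and bound the others by (iii). For the identities use $V(f)\le f(i)$, which holds because $\hat f\ge0$ implies $f(i\kappa)\ge0$.
\end{proof}

For example, take $N$ branes with equal $g$, where $c^{-1}\log g$ is fixed and $c^{-1}\log N$ tends to a positive constant. Suppose that, uniformly in $a$, each $aa$ sector has $e^{o(c)}$ primaries below $\xi$, and at most $g^2e^{\lambda x+o(c)}$ primaries with $0\le x_j\le x$ for bounded $x$. If all mixed sectors have gap at least $\xi(1+r^2)$, then (\ref{count}) becomes
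\[
N^2g^2\le e^{o(c)}N\big(e^{\lambda s(r)}+g^2\big).
\]
The last term is negligible compared with the left side. Hence
\begin{equation}
\min_{a\ne b}h^{(min)}_{ab}\le H(Ng^2)+o(c).
\end{equation}
For such families, the bound of Theorem \ref{main} thus holds with no assumption on the bulk spectrum.

\subsection{Boundary Entropy}

Consider one boundary with gap at least $\xi(1+r^2)$. Then (\ref{count}) gives $g^2\le e^{E+\lambda s(r)}$. Dividing (\ref{oc}) by $g^2$ and exchanging the channels gives an equation of the same form with $g\to1/g$. We have never used integrality of the multiplicities, so a bulk scalar gap of at least $2\xi(1+r'^2)$ gives $g^{-2}\le e^{E+\lambda s(r')}$. Up to $O(\sqrt{c\log c})$, therefore,
\begin{equation}\label{gb}
\frac c6\log\sinh\frac{\pi r'}{2}\ \le\ \log g\ \le\ -\frac c6\log\sinh\frac{\pi r}{2}.
\end{equation}
In particular, the two gaps of any BCFT obey
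\begin{equation}\label{kw}
\sinh\frac{\pi r}{2}\,\sinh\frac{\pi r'}{2}\le1+o(1).
\end{equation}
By Theorem \ref{sharp}(b), every fixed choice of $r$, $r'$ and $c^{-1}\log g$ that satisfies (\ref{gb}) strictly is realized by a positive solution. So (\ref{gb}) and (\ref{kw}) are optimal.

It was shown in \cite{CMW} that for $c>24$ either $h_{gap}<(c+8)/16$ or $\Delta_{gap}<(c+8)/8$. At large $c$, equation (\ref{kw}) lowers these values to about $c/18.253$ and $c/9.1266$, and extends the statement to unequal gaps. The same paper reported bounds on $\log g$ that are linear in $c$ when $h_{gap}=\Delta_{gap}/2=c/24$. Theorem \ref{sharp}(b) shows that this behavior cannot persist to arbitrarily large $c$ if only the annulus equation and positivity are used. Every fixed value of $c^{-1}\log g$ is eventually allowed with both gaps above those values.

\subsection{The Torus}

The torus partition function $Z(t)=\mathrm{Tr}\,e^{-2\pi t(\Delta-c/12)}$ obeys $Z(t)=Z(1/t)$. Decompose the Hilbert space under the diagonal Virasoro algebra $L_n+\bar L_n$. Modular invariance then takes the form (\ref{sum}), with one boundary, $g=1$ and central charge $2c$.

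Apply Theorem \ref{univ} with $r=r_*+2E/\lambda$. Since $s(r_*)=0$, there are at least $e^E$ states with $\Delta<\frac{2c-1}{24}(1+r^2)$. The vacuum module of the full left and right Virasoro algebra has only $e^{O(\sqrt c)}$ states in this range. Hence every compact unitary CFT has a non-vacuum primary with
\begin{equation}\label{torus}
\Delta_1\le\frac{c}{12}\Big[1+\frac{4}{\pi^2}\log^2(1+\sqrt2)\Big]+O(\sqrt{c\log c})
=\frac{c}{9.1266\ldots}+o(c).
\end{equation}
This improves the bound of \cite{HMR}, and agrees within one percent with the extrapolation of \cite{AHT}.

The constant is also optimal for the spinless modular bootstrap. To see this, put $\Delta=\frac{c-1}{12}(1+x^2)$ and $\lambda=\pi(c-1)/3$, so that the non-vacuum torus characters are $f_t(x)/\eta(it)^2$. Modular inversion now acts as $\hat f_t=t^{-1}f_{1/t}$. This is the Hankel transform, whose kernel is
\[
F(z,p)=\tfrac12\lambda|p|\,J_0(\lambda pz).
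\]
The vacuum is $V(f)=f(i)-2f(i\kappa_1)+f(i\kappa_2)$ with $\kappa_n^2=1-4\pi n/\lambda$, and
\[
\rho(p)=F(i,p)-2F(i\kappa_1,p)+F(i\kappa_2,p).
\]
We have $|J_0(u)|\le I_0(\Im u)$ and $I_0(u)=e^u(2\pi u)^{-1/2}(1+O(1/u))$. The latter shows that $\rho(p)/F(i,p)\to(1-e^{-2\pi|p|})^2$, uniformly for $|p|$ bounded away from zero. So (\ref{facts}) holds, and Lemma \ref{sweep} and equation (\ref{both}) follow as before.

Take $\gamma=1$ and $r=r'<r_*$. Averaging the two densities in (\ref{both}) gives a positive solution of $Z(t)=Z(1/t)$ with gap $\frac{c-1}{12}(1+r^2)$.

\section{Discussions: Is $c/24$ the Maximal Gap?}

The answer depends on the tension and the number of the branes. For branes of pure gravity, we have proved that $c/24$ is the maximal common gap in the limit $c^{-1}\log\Gamma\to\infty$. This covers a pair of branes approaching critical tension, as well as the large families considered in \cite{MTU}.

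At finite $c^{-1}\log\Gamma$, open-closed duality allows the strictly larger gap $H(\Gamma)$. It does so even when all amplitudes with identical boundaries are exactly those of gravity. A proof of $h^{(min)}_{ab}\le c/24+o(c)$ at fixed tension would therefore need more than the annulus equations and positivity.

Our optimal solutions have continuous spectra, and we do not claim that they come from BCFTs. Integrality of the multiplicities, the other sewing relations or, on the torus, spin quantization might lower the bounds. Condition (P) is an assumption, which states what we mean by pure gravity. Theorem \ref{univ} and the bounds (\ref{gb})--(\ref{torus}) do not use it. Finally, our argument relies on the Fourier transform between the two channels, so it does not address the higher dimensional results of \cite{MTU}.

\appendix
\section{Extension of the Sum Rule to Admissible Functions}

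Here the theory is fixed and constants may depend on it. As $t\to0$, equation (\ref{oc}) gives $\sum_jf_t(x_j)\le Ce^{C/t}$. The limit $t\to\infty$ similarly gives $\sum_k|B^a_k|^2f_{t'}(p_k)\le Ce^{C/t'}$ as $t'\to0$. Choosing $t=t'=1/X$, we see that the total weight of real momenta below $X$ is at most $Ce^{CX}$ in either channel. By Cauchy--Schwarz the same holds for the weights $|B^a_kB^b_k|$.

Let $\mathcal D(f)$ be the difference of the two sides of (\ref{sum}). Differentiating $\mathcal D(f_t)=0$ in $t$ gives $\mathcal D(x^{2n}f_t)=0$ for all $n$. The function $f_t(x)\cos\lambda qx$ has transform $\frac12[\hat f_t(p+q)+\hat f_t(p-q)]$. Hence $\mathcal D(f_t\cos\lambda qx)$ is entire in $q$. All its Taylor coefficients vanish, so it is zero. For real $q$, the sum of the absolute values of its terms grows at most exponentially in $|q|$.

If $f$ is admissible, shifting the contour shows that $\hat f(q)$ decays faster than any exponential. We may thus integrate term by term against $\hat f(q)\,dq$, which gives $\mathcal D(ff_t)=0$. For every $M$, both $ff_t$ and its transform are bounded on $\mathbb R$ by $C_Me^{-M|x|}$, uniformly for $0<t\le1$. Dominated convergence as $t\to0$ now gives $\mathcal D(f)=0$.

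\end{document}
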